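# Surjectivity on C^∞ and the minimum principle on characteristic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize geometrically the open sets $X\subset\mathbb R^d$ for which a constant coefficient operator of real principal type is surjective on $C^\infty(X)$. The condition is that the boundary distance satisfies the minimum principle on every characteristic hypersurface. There is no restriction on $d$, on the lower order terms, or on $\partial X$. The theorem holds for a larger class of operators with smooth real characteristic cone, which includes an open dense set of real, and of complex, principal parts. An example shows that outside this class the criterion can fail, and that surjectivity can depend on lower order terms.

## 1. Introduction

Let $P=P(\partial)$ be an operator of order $m\ge1$ on $\mathbb R^d$, $d\geq 2$, with constant complex coefficients. Let $P_m$ be its principal part, $P^t=P(-\partial)$ its transpose, and
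$$Z=Z(P)=\{\xi\in\mathbb R^d\setminus\{0\}:P_m(\xi)=0\}.$$
Throughout, $X\subsetneq\mathbb R^d$ is open, $Y=\mathbb R^d\setminus X$, and $d_X=\operatorname{dist}(\cdot,Y)$.

By Malgrange's theorem ([M], [H2, §10.6]), $P$ is surjective on $C^\infty(X)$ if and only if $X$ is *$P$-convex for supports*, that is,
$$\operatorname{dist}(\operatorname{supp}u,Y)=\operatorname{dist}(\operatorname{supp}P^tu,Y)\qquad\text{for all }u\in C_c^\infty(X).\tag{1.1}$$
It is a classical problem to express (1.1) in terms of the geometry of $X$; see [H2, §10.8]. In July 2026, Ciaś and Kalmes [CK] described it as "far from being solved".

### Previous results

Convex sets are always $P$-convex, and all open sets are $P$-convex if $P$ is elliptic. It is necessary that $d_X$ satisfy the minimum principle in characteristic *hyperplanes* [H2, Theorem 10.8.1]. Characterizations were known in the following cases (see the accounts in [K1, CK]).

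* $d=2$ (Hörmander [H2, Theorem 10.8.3]).
* First order operators (Zachmanoglou [Z]), and operators that act along a subspace and are elliptic there (Nakane [N]).
* Operators whose principal part is the wave operator (Persson [P2]).
* Real principal type in $\mathbb R^3$ (Persson [P1, P3]).
* Real principal type, when $\partial X$ contains no line segment, or when $X$ is bounded with analytic boundary (Tintarev [T1, T2]).
* Operators with a single characteristic direction (Kalmes [K1]).
* Operators that are "orthogonally degenerate" on a linear characteristic cone, including all semi-elliptic operators (Ciaś and Kalmes [CK]).

These results leave open the case of real principal type on general open sets when $d\ge4$. They do not settle it even for $\partial_1^2+\partial_2^2-\partial_3^2-\partial_4^2$.

### New results

**Definition 1.1.** A point $\nu\in Z$ is *regular* if

1. $Z$ is a real analytic submanifold near $\nu$, of any codimension, and
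2. for some $\theta\in\mathbb C^d$, the order of vanishing of $\sigma\mapsto P_m(\xi+\sigma\theta)$ at $\sigma=0$ is finite and is the same for all $\xi\in Z$ near $\nu$.

The operator $P$ is *regular* if every point of $Z$ is regular.

The second condition holds if $P_m$ has constant multiplicity along $Z$ near $\nu$. The following operators are regular, whatever their lower order terms.

* Operators of real principal type: $P_m$ is real and $dP_m\ne0$ on $Z$.
* Operators with $d\operatorname{Re}P_m$ and $d\operatorname{Im}P_m$ linearly independent on $Z$.
* Operators whose principal part is hyperbolic with constant multiplicities.
* All operators in the list of previous results. For those of [CK], the second condition holds by definition, with order $m$.

By transversality, the first two classes are open and dense among real and complex principal parts, respectively.

An embedded $C^1$ hypersurface $\Sigma$, not necessarily closed, is *characteristic* if its nonzero conormals lie in $Z$. We say that $d_X$ *satisfies the minimum principle on $\Sigma$* if
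$$\min_A d_X=\min_{\partial_\Sigma A}d_X\quad\text{for every nonempty compact }A\subset\Sigma\cap X,$$
where $\partial_\Sigma$ denotes the boundary relative to $\Sigma$. We use the same definition for affine subspaces.

**Theorem A.** *Let $P$ be regular and let $X\subsetneq\mathbb R^d$ be any open set. Then $P$ is surjective on $C^\infty(X)$ if and only if $d_X$ satisfies the minimum principle on every real analytic characteristic hypersurface.*

Theorem 2.2 below is more precise. It reduces the condition to an explicit quadratic test, and it requires regularity only at the normals of $Y$.

**Corollary B.** *If $P$ is regular and surjective on $C^\infty(X)$, then so is every nonzero constant coefficient operator $\tilde P$ with $Z(\tilde P)\subset Z(P)$. In particular, for regular operators surjectivity depends only on the real cone $Z$.*

Regularity cannot be omitted, even when the characteristic cone is a plane.

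**Theorem C.** *Let $P=\partial_x(\partial_x-i\partial_y)+\partial_t$ and $X=\{(t,x,y)\in\mathbb R^3:(t,x)\ne(0,0)\}$. Then $P$ is surjective on $C^\infty(X)$. However, its principal part is not, and $d_X$ violates the minimum principle on an analytic characteristic surface.*

We do not obtain a characterization for general non-regular operators. By Theorem C, any such characterization must involve lower order terms.

### Method

We follow the scheme of Kalmes' Runge theorem [K2], in which $P$-convexity is a hypothesis. In one direction, Holmgren's theorem confines supports. In the other, Hörmander's half-space null solution [H1, Theorem 8.6.7] is reshaped to fit the geometry. It is then cut off where the error is harmless, which gives a test function violating the duality criterion.

In [K2] the reshaped solution is supported between two parallel characteristic hyperplanes. Here we superpose half-space solutions over a complex cycle of characteristic directions, so that the support is bounded by an envelope of such hyperplanes (Section 3). Null solutions for curved analytic characteristics go back to Persson (see [P1]) and Komatsu [Ko], among others. We give a self-contained construction.

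The main new step is Section 5. It replaces an arbitrary support touching an arbitrary closed set by one of these envelopes. It uses doubling of variables and Alexandrov's theorem, as in the theory of viscosity solutions [CIL], together with a symplectic identity.

## 2. The precise statement

A vector $\xi\ne0$ is a *normal* of a closed set $F$ at $z\in F$ if, for some $C$,
$$(z'-z)\cdot\xi\le C|z'-z|^2\quad\text{for all }z'\in F\text{ near }z.$$
If a smooth function $f$ has a local minimum on $F$ at $z$ and $\nabla f(z)\neq0$, then $-\nabla f(z)$ is a normal.

A *characteristic pair* $(F,K)$ consists of compact sets $K\subset F$ such that all normals of $F$ at points of $F\setminus K$ lie in $Z$. An example is $(A,\partial_\Sigma A)$, where $A$ is a compact subset of a characteristic hypersurface $\Sigma$.

Besides (1.1), we use three standard results.

**(F1)** (Holmgren; [H1, Theorem 8.6.5].) If $Pu=0$ near $z\in\operatorname{supp}u$, then every normal of $\operatorname{supp}u$ at $z$ lies in $Z$. Since $Z(P^t)=Z(P)$, the pair $(\operatorname{supp}u,\operatorname{supp}P^tu)$ is characteristic for $u\in C_c^\infty$.

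**(F2)** ([H1, Theorem 8.6.8].) Let $X_1\subset X_2$ be open and convex, and suppose that every characteristic hyperplane meeting $X_2$ meets $X_1$. Then a solution of $Pu=0$ in $X_2$ that vanishes in $X_1$ vanishes in $X_2$.

**(F3)** (Alexandrov; [V, Theorem 14.25].) Let $\Psi$ be semiconcave on an open ball. For almost every $w$ there is a symmetric bilinear form $Q$ such that
$$\Psi(w+u)=\Psi(w)+\nabla\Psi(w)\cdot u+\tfrac12Q(u,u)+o(|u|^2),$$
and every supergradient of $\Psi$ at $w+u$ equals $\nabla\Psi(w)+Q(u,\cdot)+o(|u|)$, uniformly in the choice of supergradient.

Let $\nu\in Z$ be regular. Affine coordinates $(t,x,s)\in\mathbb R^r\times\mathbb R^k\times\mathbb R$ are *adapted to $\nu$* if, in the dual coordinates, $\nu$ is a positive multiple of $(0,0,1)$ and the rays of $Z$ near $\nu$ are generated by
$$\omega(p)=(H(p),p,1),\qquad p\in\mathbb R^k\text{ small},$$
with $H$ real analytic, $H(0)=0$ and $H'(0)=0$. Such coordinates exist and can be chosen orthonormal. Here $r\geq1$ is the codimension of $Z$, and the $t$-space is $(T_\nu Z)^\perp$. For real principal type it is the bicharacteristic direction.

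Let $H_t$ be the Hessian of $p\mapsto t\cdot H(p)$ at $p=0$. The case $k=0$ is allowed, with the usual conventions for $\mathbb R^0$.

**Definition 2.1.** An *obstruction* for $X$ consists of coordinates adapted to a regular point of $Z$, a compact set $T\subset\mathbb R^r$, a number $\rho>0$, and a real symmetric $k\times k$ matrix $B$, such that $H_t+B$ is invertible for all $t\in T$ and the following hold.

* **(O1)** The set $T_0=\{t\in T:(t,0,0)\in Y\}$ is nonempty and lies in the interior of $T$.
* **(O2)** Every $(t,x,s)\in Y$ with $t\in T$, $|x|\le\rho$, $|s|\le\rho$ satisfies
$$s\ge\tfrac12\,x\cdot(H_t+B)^{-1}x.$$

**Theorem 2.2.** *Suppose that every normal of $Y$ that lies in $Z$ is regular. Then the following are equivalent.*

* **(a)** *$P$ is surjective on $C^\infty(X)$.*
* **(b)** *$d_X$ satisfies the minimum principle on every $C^1$ characteristic hypersurface.*
* **(c)** *$d_X$ satisfies the minimum principle on every real analytic characteristic hypersurface.*
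* **(d)** *There is no obstruction for $X$.*
* **(e)** *$\operatorname{dist}(F,Y)=\operatorname{dist}(K,Y)$ for every characteristic pair $(F,K)$ with $F\subset X$.*

## 3. Null solutions and the effect of an obstruction

**Proposition 3.1.** *Use coordinates adapted to a regular point. Let $T\subset\mathbb R^r$ be compact, let $t_0\in T$, and let $B$ be real symmetric with $M(t)=H_t+B$ invertible on $T$. Then:*

1. *There is a real analytic function $\varphi(t,x)$ near $T\times\{0\}$ whose graph $s=\varphi$ is characteristic, with*
$$\varphi(t,x)=\tfrac12x\cdot M(t)^{-1}x+O(|x|^3).$$
2. *There is a smooth solution of $Pu=0$ near $T\times\{0\}\times\{0\}$ with*
$$(t_0,0,0)\in\operatorname{supp}u\subset\{s\le\varphi(t,x)\}.$$

*The same holds for $P^t$, with the same $\varphi$.*

**Proof.** Write $y=(y',s)$, $y'=(t,x)$ and $y_0=(t_0,0,0)$.

*The phase.* Put
$$\Phi(y',p)=t\cdot H(p)+x\cdot p+\tfrac12p\cdot Bp,$$
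extended holomorphically to small $p\in\mathbb C^k$. At $x=p=0$ we have $\Phi_p=0$ and $\Phi_{pp}=M(t)$. So for $y'$ near $T\times\{0\}$ there is a unique small critical point
$$p_c(y')=-M(t)^{-1}x+O(|x|^2),$$
and it is real and analytic in $y'$. Set $\varphi(y')=-\Phi(y',p_c(y'))$. This function has the stated expansion, and $d(s-\varphi)=\omega(p_c)\in Z$. This proves part 1.

Taylor's formula with integral remainder gives
$$\Phi=-\varphi+(p-p_c)\cdot A(y',p)(p-p_c),$$
where $A$ is symmetric, holomorphic in $p$, and equal to $M(t)/2$ at $x=p=0$. Fix a branch of the square root on $\mathbb C\setminus i(-\infty,0]$. This domain contains $\mathbb R\setminus\{0\}$. So the holomorphic functional calculus defines a symmetric invertible matrix $A^{1/2}$ for all $y'$ near $T\times\{0\}$ and small $p$.

By the inverse function theorem and compactness of $T$, the map $p\mapsto v=A^{1/2}(p-p_c)$ has an inverse $p=\pi(y',v)$ for $|v|<2\varepsilon$, with a fixed $\varepsilon>0$. It is smooth in $(y',v)$ and holomorphic in $v$, and
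$$s+\Phi(y',\pi(y',v))=s-\varphi(y')+|v|^2\qquad\text{for real }v.\tag{3.1}$$
Put $J=\det\partial_v\pi$, which does not vanish.

*Exponential solutions.* Take $\theta$ from Definition 1.1, and let $\mu\ge1$ be the order of vanishing. Let $\theta_s$ be the last component of $\theta$, and put $\theta(p)=\theta-\theta_s\omega(p)$. The last component of $\theta(p)$ is zero. By homogeneity of $P_m$, replacing $\theta$ by $\theta(p)$ does not change the order of vanishing at $\omega(p)$. Hence
$$P_m(\omega(p)+\sigma\theta(p))=\sigma^\mu g(p,\sigma),\qquad g(0,0)\neq0,$$
first for real $p$, and then by analytic continuation for small complex $p$, with $g$ holomorphic. Therefore
$$(-\lambda)^{-m}P\big(-\lambda(\omega(p)+\sigma\theta(p))\big)=\sigma^\mu g(p,\sigma)+O(|\lambda|^{-1}).$$

By Rouché's theorem, for $|\lambda|>\lambda_0$ and small $p$ this function has exactly $\mu$ zeros $\sigma_j$ in a fixed small disc, counted with multiplicity. They satisfy $|\sigma_j|\le C|\lambda|^{-1/\mu}$. By the argument principle,
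$$E(y,p,\lambda)=\sum_{j=1}^\mu\exp\big(-\lambda\sigma_j\,\theta(p)\cdot(y-y_0)\big)$$
is holomorphic in all its variables. For bounded $y\in\mathbb C^d$ we have $|E|\le\mu\exp(C|\lambda|^{1-1/\mu})$. The function $W=e^{-\lambda(s+\Phi)}E$ satisfies $P(\partial_y)W=0$.

*Superposition.* Fix $1-1/\mu<\gamma'<\gamma<1$. Let $G$ be $W$ or any $y$-derivative of $W$. Then $G=e^{-\lambda(s+\Phi)}\tilde E$. By Cauchy's estimates, $\tilde E$ and each of its $(y,p)$-derivatives are $O(\exp(C|\lambda|^{\gamma'}))$, after shrinking the domain of $p$. For real $v$ and $\lambda_1>\lambda_0$ define
$$\widehat G(y,v)=\frac1{2\pi i}\int_{\operatorname{Re}\lambda=\lambda_1}G(y,\pi(y',v),\lambda)\,e^{-\lambda^\gamma}\,d\lambda .$$
The exponent in (3.1) is real, and $\operatorname{Re}\lambda^\gamma\ge\cos(\gamma\pi/2)|\lambda|^\gamma$. So $\widehat G$ is smooth and independent of $\lambda_1$. Letting $\lambda_1\to\infty$ gives
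$$\widehat G(y,v)=0\quad\text{if }|v|^2\ge\varphi(y')-s.\tag{3.2}$$

Restrict $y$ to a neighbourhood of $T\times\{0\}\times\{0\}$ on which $\varphi-s<\varepsilon^2$. Then
$$I[G](y)=\int_{v\in\mathbb R^k,\ |v|<2\varepsilon}\widehat G(y,v)J(y',v)\,dv$$
has an integrand supported in $|v|\le\varepsilon$.

Put $V_j=(\partial_v\pi)^{-1}\partial_{y_j}\pi$. The cofactor matrix of $\partial_v\pi$ is divergence free, so $\partial_{y_j}J=\operatorname{div}_v(JV_j)$. Since $G$ is holomorphic in $p$, the chain rule gives
$$\partial_{y_j}(\widehat GJ)=\widehat{\partial_{y_j}G}\,J+\operatorname{div}_v(\widehat GJV_j).$$
Thus $\partial_{y_j}I[G]=I[\partial_{y_j}G]$. It follows that $u=I[W]$ satisfies $Pu=0$. By (3.2), $u=0$ for $s\ge\varphi$.

*Nontriviality.* On the line $y=(t_0,0,-\tau)$ we have $E=\mu$. Hence
$$u(t_0,0,-\tau)=\mu\int f(\tau-|v|^2)\,J(t_0,0,v)\,dv,$$
where $f$ is the inverse Laplace transform of $e^{-\lambda^\gamma}$.

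The function $f$ is smooth and supported in $[0,\infty)$. It is nonnegative by Bernstein's theorem, because $e^{-\lambda^\gamma}$ is completely monotone. Also $0\in\operatorname{supp}f$, since otherwise $e^{-\lambda^\gamma}$ would decay exponentially. For small $v$, the quotient $J(t_0,0,v)/J(t_0,0,0)$ has positive real part. So $u(t_0,0,-\tau)\ne0$ whenever $\tau$ is small and $f(\tau)>0$. Therefore $y_0\in\operatorname{supp}u$.

Finally, $P^t$ has principal part $(-1)^mP_m$, so the same proof applies to it. ∎

**Proposition 3.2.** *If there is an obstruction for $X$, then (a) and (c) fail.*

**Proof.** For small $\kappa>0$ we have
$$(M(t)+\kappa I)^{-1}=M(t)^{-1}-\kappa M(t)^{-2}+O(\kappa^2),$$
uniformly on $T$. Apply Proposition 3.1 to $P^t$, with $B+\kappa I$ in place of $B$ and with some $t_0\in T_0$.

After decreasing $\rho$, the solution $u$ is defined near the box
$$\mathcal B=T\times\{|x|\le\rho\}\times[-\rho,\rho],$$
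and $|\varphi|\le\rho/2$ on $\mathcal B$. By (O2) we may also assume that, for some $c>0$,
$$s\ge\varphi(t,x)+c|x|^2\quad\text{on }Y\cap\mathcal B.\tag{3.3}$$
So $Y\cap\mathcal B\cap\{s\le\varphi\}$ equals $C_0=T_0\times\{0\}\times\{0\}$. By (O1), this is a compact subset of the interior of $\mathcal B$.

Choose $\chi\in C_c^\infty(\operatorname{int}\mathcal B)$ equal to $1$ near $C_0$. Then $\operatorname{supp}P^t(\chi u)$ is a compact subset of $X$. Put $u_\epsilon(t,x,s)=(\chi u)(t,x,s+\epsilon)$. By (3.3), $u_\epsilon\in C_c^\infty(X)$ for small $\epsilon>0$. Its support contains $(t_0,0,-\epsilon)$, which tends to a point of $Y$ as $\epsilon\to0$. But $\operatorname{dist}(\operatorname{supp}P^tu_\epsilon,Y)$ stays bounded away from zero. So (1.1) fails, and hence (a) fails.

Next, let $A_\epsilon$ be the part of the analytic characteristic hypersurface $s=\varphi-\epsilon$ lying over $T\times\{|x|\le\rho\}$. For small $\epsilon>0$ we have $A_\epsilon\subset X$ and $\min_{A_\epsilon}d_X=O(\epsilon)$. The relative boundary of $A_0$ is compact and disjoint from $Y$. So $d_X$ stays bounded away from zero on the relative boundary of $A_\epsilon$, and (c) fails. ∎

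## 4. Propagation of normals

The next lemma is a form of Bony's propagation theorem ([B]; see also [H1, §8.5]). We include a short proof that works in any codimension.

**Lemma 4.1.** *Let $(F,K)$ be a characteristic pair, and let $\xi$ be a normal of $F$ at $z\in F\setminus K$. Suppose $Z$ is a smooth manifold near $\xi$. Then $F$ contains a neighbourhood of $z$ in $z+(T_\xi Z)^\perp$.*

**Proof.** Assume $z=0$ and $|\xi|=1$. Choose $R>0$ so small that the open ball $B(2R\xi,2R)$ misses $F$ and its closure misses $K$. Choose a smooth map $g:S^{d-1}\to\mathbb R^r$ that vanishes on $Z\cap S^{d-1}$ and whose spherical gradients $\nabla g_j(\xi)$ form a basis of $(T_\xi Z)^\perp$. For $\varrho\in\{R,2R\}$ and small $\gamma\in\mathbb R^r$, put
$$E_\varrho(\zeta,\gamma)=\max_{|\eta|=1}\big[(\varrho\xi-\zeta)\cdot\eta-\varrho+\gamma\cdot g(\eta)\big],\qquad e_\varrho(\gamma)=\min_{\zeta\in F}E_\varrho(\zeta,\gamma).$$

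For $\gamma=0$ and $\zeta$ near $F$, the maximum equals $|\varrho\xi-\zeta|-\varrho$ and is attained at a unique nondegenerate point. So for small $\gamma$ the maximizer $\eta$ is unique and smooth in $(\zeta,\gamma)$, and
$$\nabla_\zeta E_\varrho=-\eta,\qquad\nabla_\gamma E_\varrho=g(\eta).$$

We have $e_\varrho(0)=0$, and $E_\varrho(\cdot,0)>0$ on $K$. Hence for small $\gamma$ every minimizer $\zeta$ lies outside $K$. The corresponding $\eta$ is a normal of $F$ at $\zeta$, so $\eta\in Z$ and $g(\eta)=0$. It follows that
$$e_\varrho(\gamma')\le e_\varrho(\gamma)+C|\gamma'-\gamma|^2$$
for all small $\gamma,\gamma'$. Thus $e_\varrho\equiv0$ near $0$.

Let $\zeta\in F$ minimize $E_R(\cdot,\gamma)$, and let $\eta$ be the maximizer for $E_{2R}(\zeta,\gamma)$. Then
$$0\le E_{2R}(\zeta,\gamma)\le E_R(\zeta,\gamma)+R(\xi\cdot\eta-1)=R(\xi\cdot\eta-1).$$
So $\eta=\xi$ and $E_{2R}(\zeta,\gamma)=0$, which gives $\zeta\cdot\xi=0$. The critical point equation at $\eta=\xi$ now reads $\zeta=\sum_j\gamma_j\nabla g_j(\xi)$. This point therefore lies in $F$ for every small $\gamma$. ∎

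## 5. Construction of an obstruction

**Proposition 5.1.** *Let $(F,K)$ be a characteristic pair with $F\subset X$ and*
$$\delta:=\operatorname{dist}(F,Y)<\operatorname{dist}(K,Y).$$
*Let $z_0\in F$ and $y_0\in Y$ satisfy $|y_0-z_0|=\delta$. Suppose that $\nu=y_0-z_0$ is a regular point of $Z$. Then there is an obstruction for $X$.*

**Proof.** Use orthonormal coordinates adapted to $\nu$, so that $\nu=(0,0,\delta)$. Write $y=(y_t,y_x,y_s)$ and
$$y\cdot\omega'(p)=\nabla_p\big(y\cdot\omega(p)\big)=y_x+H'(p)^{\mathsf T}y_t.$$
For small $p$ the point $\omega(p)$ is regular. The space
$$L_p=(T_{\omega(p)}Z)^\perp=\{l:\ l\cdot\omega(p)=0,\ l\cdot\omega'(p)=0\}$$
is mapped isomorphically onto $\mathbb R^r$ by $l\mapsto l_t$, with uniformly bounded inverse.

Replace $(F,K)$ by $(F+\nu,K+\nu)$. Now $F\cap Y\ne\emptyset$ and $K\cap Y=\emptyset$. For $z\in F$, $y\in Y$ and $v=y-z$ we have $|v+\nu|\ge\delta$, that is,
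$$v_s\ge-|v|^2/(2\delta).\tag{5.1}$$

### Step 1. A family of minimization problems

Put $h=\delta/2$. For $w=(a,b)\in\mathbb R^k\times\mathbb R^k$ define
$$G(z,y,w,p)=y\cdot\omega(p+b)-z\cdot\omega(p)-a\cdot(p+\tfrac12b)-\tfrac h2|p|^2,$$
$$D(z,y,w)=\frac{|y_t-z_t|^2}{2h}+\max_{|p|\le\rho_0}G(z,y,w,p).$$
Here $\rho_0>0$ is small and fixed, $z$ ranges over a fixed open ball containing $F$, $|y-z|<2\varepsilon$, and $|w|<\varepsilon$.

If $\varepsilon$ is small, then $G_{pp}\le-\frac h2I$ for $|p|\le\rho_0$, and $G_p=O(\varepsilon)$ at $p=0$. So the maximum is attained at a unique interior point $p=O(\varepsilon)$, and $D$ is smooth with bounded second derivatives.

Let
$$\mathcal K=\{(z,y)\in F\times Y:|y-z|\le\varepsilon\},\qquad\Psi(w)=\min_{\mathcal K}D(\cdot,\cdot,w).$$
The set $\mathcal K$ is compact and nonempty, and $\Psi$ is semiconcave.

For $(z,y)\in\mathcal K$, $v=y-z$ and $w=0$, the choice $p=v_x/h$ gives
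$$D(z,y,0)\ge v_s+\frac{|v|^2-v_s^2}{\delta}-C|v|^3\ge\frac{|v|^2}{4\delta}$$
if $\varepsilon$ is small. For the last inequality, use $v_s-v_s^2/\delta\ge0$ when $v_s\ge0$, and use (5.1) when $v_s<0$.

Also $D(z,z,0)=0$. So the minimizers for $w=0$ are exactly the pairs $(z,z)$ with $z\in F\cap Y$. By compactness there is an open ball $\mathcal W$ about $0$ such that, for $w\in\mathcal W$, every minimizer satisfies
$$|y-z|<\varepsilon/2,\qquad z\notin K.\tag{5.2}$$

Let $(z,y)$ be such a minimizer, with maximizing point $p$. Then
$$-\nabla_zD=\omega(p)+\big((y_t-z_t)/h,0,0\big)$$
is a normal of $F$ at $z$, so it lies in $Z$. Since it is close to $(0,0,1)$, this forces $y_t=z_t$. Thus $\omega(p)$ is a normal of $F$ at $z$.

More precisely, for $z'\in F$ with $|z'-z|\le\varepsilon/2$, the number $n=(z'-z)\cdot\omega(p)$ satisfies $n\le C|z'-z|^2$ with a uniform $C$. If $z'_t=z_t$, then $|z'-z|^2\le3|z_x'-z_x|^2+2n^2$. When $n$ is positive and small, the term $n^2$ can be absorbed. So there are uniform constants $C$ and $r_1>0$ with
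$$(z'-z)\cdot\omega(p)\le C|z_x'-z_x|^2\quad\text{if }z'\in F,\ z'_t=z_t,\ |z'-z|\le r_1.\tag{5.3}$$

### Step 2. Labels of minimizers

Put $\psi_z(p)=z\cdot\omega(p)+\frac h2|p|^2$. To a minimizer with maximizing point $p$ we attach the *label* $(q,p,c)$, where
$$q=\nabla\psi_z(p),\qquad c=\psi_z(p).$$
The values $\nabla\psi_z(p)$ and $\psi_z(p)$ do not change when $z$ is moved along $L_p$. The equation $G_p=0$ gives
$$y\cdot\omega'(p+b)=q+a,\qquad \nabla_wD=(-p-\tfrac12b,\ q+\tfrac12a).\tag{5.4}$$
The last vector is a supergradient of $\Psi$ at $w$.

*Claim.* There are an open ball $\mathcal W'\subset\mathcal W$, a dense subset $\mathcal W''\subset\mathcal W'$, and a choice of one minimizer for each $w\in\mathcal W''$, such that any two of the chosen labels satisfy
$$c'-c-q'\cdot(p'-p)\le C\big(|q'-q|^2+|p'-p|^2\big).\tag{5.5}$$

To prove this, consider the countably many balls $U$ with rational centre and radius and with diameter at most a small constant $r_2$. Let $\mathcal W_U$ be the set of $w\in\mathcal W$ that have a minimizer with $z\in U$ and
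$$z+l\in F\quad\text{for all }l\in L_p\text{ with }|l_t|\le\operatorname{diam}U.$$
By Lemma 4.1, these sets cover $\mathcal W$. By Baire's theorem, some $\mathcal W_U$ is dense in a ball $\mathcal W'$. Put $\mathcal W''=\mathcal W_U\cap\mathcal W'$, and choose minimizers as in the definition of $\mathcal W_U$.

Let $z,z'\in U$ come from two chosen minimizers. Move $z'$ along $L_{p'}$ to the point $z''$ with $z''_t=z_t$. Then $z''\in F$, and $|z''-z|\le r_1$ if $r_2$ is small enough. Moreover,
$$z''_x-z_x=q'-q-h(p'-p)-(H'(p')-H'(p))^{\mathsf T}z_t=O(|q'-q|+|p'-p|),$$
$$(z''-z)\cdot\omega(p)=\psi_{z''}(p)-\psi_z(p)=c'+q'\cdot(p-p')-c+O(|p'-p|^2).$$
Now (5.3) gives (5.5), which proves the claim.

### Step 3. A Lagrangian subspace

Choose $w^*=(a^*,b^*)\in\mathcal W'$ at which (F3) holds for $\Psi$, with Hessian $Q$. By (5.4), all minimizers at $w^*$ have the same $(q,p)=(q^*,p^*)$. Also by (5.4), there is a linear map $\Pi$ of $\mathbb R^{2k}$ such that all minimizers at $w^*+u$ satisfy
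$$(q,p)=(q^*,p^*)+\Pi u+o(|u|).\tag{5.6}$$
For $u=(\alpha,\beta)$ and $u'=(\alpha',\beta')$, define the symplectic form $\Omega(u,u')=\beta\cdot\alpha'-\alpha\cdot\beta'$. Differentiating the supergradient in (5.4) gives
$$Q(u,u')=-\Omega(\Pi u+\tfrac12u,\,u').\tag{5.7}$$
The symmetry of $Q$ therefore means that
$$\Omega(\Pi u,u')+\Omega(u,\Pi u')=-\Omega(u,u').\tag{5.8}$$

We next show that
$$\Omega(\Pi u,\Pi u')=0\quad\text{for all }u,u'.\tag{5.9}$$
Put $u(\vartheta)=u\cos\vartheta+u'\sin\vartheta$, and write $\Pi u(\vartheta)=(\hat q(\vartheta),\hat p(\vartheta))$. Fix $N$, and let $\vartheta_j=2\pi j/N$ for $j\in\mathbb Z/N\mathbb Z$. For small $\tau>0$ choose $w_j\in\mathcal W''$ within $\tau^2$ of $w^*+\tau u(\vartheta_j)$.

Sum (5.5) over consecutive vertices of this closed polygon. The terms $c_{j+1}-c_j$ sum to zero, and so do the terms $q^*\cdot(p_{j+1}-p_j)$. Divide by $\tau^2$, use (5.6), and let $\tau\to0$. This gives
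$$-\sum_j\hat q(\vartheta_{j+1})\cdot\big(\hat p(\vartheta_{j+1})-\hat p(\vartheta_j)\big)\le C'/N,$$
with $C'$ independent of $N$. Letting $N\to\infty$, we obtain
$$\pi\,\Omega(\Pi u,\Pi u')=-\oint\hat q\cdot d\hat p\le0.$$
Interchanging $u$ and $u'$ proves (5.9).

Replace $u$ by $\Pi u$ in (5.8) and use (5.9). This gives $\Pi^2=-\Pi$, so $\mathbb R^{2k}=\operatorname{im}\Pi\oplus\ker\Pi$. Both summands are isotropic, by (5.9) and (5.8) respectively. Hence both have dimension $k$.

Put $\ell=\operatorname{im}\Pi$. On $\ell$ we have $\Pi u=-u$, so (5.7) yields
$$Q(u,u')=\tfrac12\Omega(u,u')\quad\text{for }u\in\ell,\ u'\in\mathbb R^{2k}.\tag{5.10}$$
In particular, $Q(u,u)=0$ for $u\in\ell$.

### Step 4. The contact set

Fix a minimizer $(z^*,y^*)$ at $w^*$. Put $p^\circ=p^*+b^*$ and $t^*=z^*_t=y^*_t$. Let $z(t)\in z^*+L_{p^*}$ and $y(t)\in y^*+L_{p^\circ}$ be the points with first component $t$. Set
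$$T_0=\{t\in\mathbb R^r:(z(t),y(t))\in\mathcal K\}.$$
This set is compact and contains $t^*$.

The value and the gradient of $G(z(t),y(t),w^*,\cdot)$ at $p^*$ do not depend on $t$. By concavity, $(z(t),y(t))$ is therefore a minimizer at $w^*$, with maximizing point $p^*$, for every $t\in T_0$. In particular, $\omega(p^*)$ is a normal of $F$ at $z(t)\notin K$.

By Lemma 4.1 and (5.2), there is a compact neighbourhood $T$ of $T_0$ such that
$$z(t)\in F,\quad|y(t)-z(t)|<\varepsilon/2\qquad\text{for }t\in T.$$
Consequently,
$$\{t\in T:y(t)\in Y\}=T_0\subset\operatorname{int}T.\tag{5.11}$$

Introduce the affine coordinates
$$t=y_t,\qquad\bar x=(y-y^*)\cdot\omega'(p^\circ),\qquad\bar s=(y-y^*)\cdot\omega(p^\circ).$$
They are adapted to the regular point $\omega(p^\circ)$, with $H$ replaced by
$$\bar H(\beta)=H(p^\circ+\beta)-H(p^\circ)-H'(p^\circ)\beta.$$
In these coordinates $y(t)=(t,0,0)$, so (5.11) is (O1). It remains true if $T$ is replaced by a smaller compact neighbourhood of $T_0$.

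### Step 5. The quadratic inequality

Let $y\in Y$ have coordinates $(t,\bar x,\bar s)$ with $t\in T$ and $|\bar x|,|\bar s|\le\rho$. If $\rho$ is small, then $(z(t),y)\in\mathcal K$. Let $u=(\alpha,\beta)$ be small. Using (5.4), we find at the point $(z(t),y,w^*+u,p^*)$ that
$$G=\Psi(w^*)+\nabla\Psi(w^*)\cdot u+\bar s+\beta\cdot\bar x+t\cdot\bar H(\beta)-\tfrac12\alpha\cdot\beta,$$
$$G_p=\bar x+\nabla(t\cdot\bar H)(\beta)-\alpha.$$
Since $G_{pp}\le-\frac h2I$ and $y_t=z(t)_t$, we have
$$\Psi(w^*+u)\le D(z(t),y,w^*+u)\le G+|G_p|^2/h.$$
Define $N_tu=\alpha-\bar H_t\beta$. Expanding $\bar H$ and $\Psi$ to second order gives
$$\bar s+\beta\cdot\bar x-\tfrac12\beta\cdot N_tu+\tfrac2h|\bar x-N_tu|^2\ \ge\ \tfrac12Q(u,u)-o(|u|^2).\tag{5.12}$$
The error is uniform in $y$. Note also that, since $\bar H_t$ is symmetric,
$$\Omega(u,u')=\beta\cdot N_tu'-\beta'\cdot N_tu.\tag{5.13}$$

*Claim.* For $t\in T_0$, the map $N_t:\ell\to\mathbb R^k$ is bijective.

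Indeed, take $y=y(t)$ in (5.12) and rescale $u$. This shows that the quadratic form
$$\Lambda(u)=-\beta\cdot N_tu+\tfrac4h|N_tu|^2-Q(u,u)$$
is nonnegative on $\mathbb R^{2k}$. Suppose $u\in\ell$ and $N_tu=0$. Then $\Lambda(u)=0$, so the differential of $\Lambda$ vanishes at $u$. By (5.10) and (5.13), for every $u'$,
$$0=-\beta\cdot N_tu'-2Q(u,u')=-2\beta\cdot N_tu'.$$
As $N_t$ maps $\mathbb R^{2k}$ onto $\mathbb R^k$, we get $\beta=0$, and then $\alpha=\bar H_t\beta=0$. Since $\dim\ell=k$, the claim follows.

Shrink $T$ so that $N_t|_\ell$ is bijective for all $t\in T$. Define $R(t)$ by
$$\beta=-R(t)N_tu\qquad\text{for }u=(\alpha,\beta)\in\ell.$$
This matrix is symmetric, by (5.13) and the isotropy of $\ell$. In (5.12), choose $u\in\ell$ with $N_tu=\bar x$. Then $|u|\le C|\bar x|$ and $Q(u,u)=0$, so
$$\bar s\ge\tfrac12\bar x\cdot R(t)\bar x-o(|\bar x|^2),\tag{5.14}$$
uniformly for $t\in T$. When $\bar x=0$, this reads $\bar s\ge0$.

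Put $R=R(t^*)$. On $\ell$ we have $N_t=(I+\bar H_{t-t^*}R)N_{t^*}$. Now translate the $t$-coordinate so that $t^*=0$. Then $S_t=I+\bar H_tR$ is invertible on $T$, and $R(t)=RS_t^{-1}$.

For small $\kappa>0$, the matrix $R_\kappa=R-\kappa I$ is invertible. Put $B=R_\kappa^{-1}$. Then $\bar H_t+B$ is invertible on $T$, and
$$(\bar H_t+B)^{-1}=R_\kappa(I+\bar H_tR_\kappa)^{-1}=R(t)-\kappa\,(S_t^{-1})^{\mathsf T}S_t^{-1}+O(\kappa^2).$$
Fix $\kappa$ so small that the right side is at most $R(t)-c_1I$ on $T$, for some $c_1>0$. After decreasing $\rho$, (5.14) gives (O2). ∎

## 6. Proof of the main theorem, and two special cases

**Proof of Theorem 2.2.**

(e)⇒(a) follows from (F1) and (1.1).

(e)⇒(b) follows by applying (e) to $(A,\partial_\Sigma A)$, and (b)⇒(c) is trivial.

(a)⇒(d) and (c)⇒(d) are Proposition 3.2.

(d)⇒(e). Suppose (e) fails for $(F,K)$, and let $z_0\in F$, $y_0\in Y$ realize $\operatorname{dist}(F,Y)$. Then $z_0\notin K$, and $\nu=y_0-z_0$ is a normal of $F$ at $z_0$. So $\pm\nu\in Z$. Since $-\nu$ is a normal of $Y$ at $y_0$, it is regular, and by homogeneity so is $\nu$. Proposition 5.1 now gives an obstruction. ∎

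Theorem A is a special case. Corollary B follows because every characteristic pair for $\tilde P$ is one for $P$, and the implication (e)⇒(a) needs no regularity.

The next corollary recovers the known characterizations for linear characteristic cones and extends them to all regular operators with such a cone.

**Corollary 6.1.** *Let $P$ be regular, and suppose $V=Z\cup\{0\}$ is a linear subspace. Then $P$ is surjective on $C^\infty(X)$ if and only if $d_X$ satisfies the minimum principle on every translate of $V^\perp$.*

**Proof.** A compact subset of such a translate, together with its relative boundary, is a characteristic pair. So (e) implies the minimum principle. Conversely, given an obstruction, the set $T\times\{0\}\times\{-\epsilon\}$ lies in $X$ and in a translate of $V^\perp$. By (O1), it violates the minimum principle for small $\epsilon>0$. ∎

Here is an evaluation of the test for curved cones.

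**Corollary 6.2.** *Let $P$ be regular and let $V\subsetneq\mathbb R^d$ be a linear subspace. Then $P$ is surjective on $C^\infty(\mathbb R^d\setminus V)$ if and only if there is no point of $V^\perp\cap Z$ at which $V^\perp$ and $Z$ are transversal.*

**Proof.** Transversality at $\nu$ means $V\cap(T_\nu Z)^\perp=\{0\}$. Suppose it holds, and take linear coordinates adapted to $\nu$. Then $V\subset\{s=0\}$, and $B=-I$ with a small closed ball $T$ about $0$ is an obstruction.

Conversely, suppose there is an obstruction at $\nu$. By (O2), $-\nu$ is a normal of $V$, so $\nu\in V^\perp$. By (O1), $T_0$ is a nonempty compact and relatively open subset of a translate of $V\cap(T_\nu Z)^\perp$. So this space is $\{0\}$. ∎

## 7. Proof of Theorem C

Here $Z\cup\{0\}$ is the plane of covectors with zero $x$-component, and $d_X=(t^2+x^2)^{1/2}$. The surface $t=1+y^2$ is characteristic, and the restriction of $d_X$ to it has a strict minimum at $x=y=0$. So the minimum principle fails.

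The principal part has the factor $\partial_x$, and the equation $\partial_xf=(t^2+x^2)^{-1}$ has no solution in $C^\infty(X)$. Indeed, $f(t,1,0)-f(t,-1,0)$ would be unbounded as $t\to0$. So the principal part is not surjective.

It remains to verify (1.1) for $P$. Suppose $u\in C_c^\infty(X)$ and
$$\delta=\operatorname{dist}(\operatorname{supp}u,Y)<\operatorname{dist}(\operatorname{supp}P^tu,Y).$$
By (F1), a point of $\operatorname{supp}u$ nearest to $Y$ has $x=0$ and $t=\pm\delta$. Translate this point to the origin, and reflect $t$ if necessary. Then $0\in\operatorname{supp}u$, and $u=0$ where $(t+\delta)^2+x^2<\delta^2$. For some $\varepsilon\in(0,\delta/2)$ and some sign $\varsigma=\pm1$,
$$u_{xx}-iu_{xy}=\varsigma u_t\qquad\text{for }|t|,|x|<2\varepsilon,\ y\in\mathbb R.$$
All characteristic planes are parallel to the $x$-axis. So (F2), applied on short intervals of negative $t$, shows that $u=0$ in this region for $t\le0$. Choose $R>0$ with $u=0$ for $|y|>R$.

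*Transforms.* For $\eta\in\mathbb C$ and $\lambda>1$, put
$$U(t,x,\eta)=\int u\,e^{-i\eta y}dy,\qquad V(x,\eta,\lambda)=\int_0^\varepsilon U(t,x,\eta)e^{-\lambda t}dt.$$
With primes denoting $x$-derivatives,
$$V''+\eta V'-\varsigma\lambda V=\varsigma e^{-\varepsilon\lambda}U(\varepsilon,x,\eta).$$
For $\kappa\in\mathbb C\setminus\{0\}$, substitute $\eta=\varsigma\lambda/\kappa-\kappa$ and set $W(x,\kappa)=V'+(\varsigma\lambda/\kappa)V$. This function is holomorphic in $\kappa$, and
$$W'-\kappa W=\varsigma e^{-\varepsilon\lambda}U(\varepsilon,x,\eta).$$
Integrate $(e^{-\kappa x}W)'$ from $0$ to $\varepsilon$ if $\operatorname{Re}\kappa\geq0$, and from $0$ to $-\varepsilon$ otherwise. For $1\le|\kappa|\le\lambda$ this gives
$$|W(0,\kappa)|\le C_1\lambda\exp\big(R|\operatorname{Im}\kappa|+R\lambda/|\kappa|-\varepsilon|\operatorname{Re}\kappa|\big).$$
Hence the subharmonic function
$$v_\lambda(\zeta)=\lambda^{-1}\log\frac{|W(0,\lambda\zeta)|}{C_1\lambda}-R\lambda^{-1/4}$$
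satisfies
$$v_\lambda(\zeta)\le R|\operatorname{Im}\zeta|-\varepsilon|\operatorname{Re}\zeta|\qquad\text{for }\lambda^{-3/4}\le|\zeta|\le1.\tag{7.1}$$

*A harmonic majorant.* For $\zeta=\varrho e^{i\vartheta}$ with $0\le\vartheta\le\pi$, let
$$\begin{aligned}g(\zeta)&=R\operatorname{Im}\zeta+\tfrac{2\varepsilon}\pi\operatorname{Im}\big(\zeta\log(\zeta/i)\big)\\&=\varrho\sin\vartheta\,\big(R+\tfrac{2\varepsilon}\pi\log\varrho\big)-\tfrac{2\varepsilon}\pi\varrho\,|\cos\vartheta|\,|\vartheta-\tfrac\pi2|.\end{aligned}$$
This function is harmonic in the upper half-plane and tends to $0$ at the origin. It majorizes the right side of (7.1) on the real axis and on the upper unit semicircle. By the maximum principle, $v_\lambda\le g+o(1)$ on the upper half of the annulus as $\lambda\to\infty$. The lower half is treated by reflection.

Fix $\varrho_0\in(0,1)$ with $R+\frac{2\varepsilon}\pi\log\varrho_0<0$. Then $g<0$ on the closed semicircle of radius $\varrho_0$. So there is $c>0$ with $v_\lambda\le-c$ on $|\zeta|=\varrho_0$ for all large $\lambda$. On $|\zeta|=\lambda^{-3/4}$ we have $v_\lambda\le o(1)$. Hadamard's three circles theorem now gives
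$$v_\lambda(\zeta)\le-c/3+o(1)\qquad\text{for }\tfrac12\lambda^{-1/2}\le|\zeta|\le2\lambda^{-1/2}.\tag{7.2}$$

*Conclusion.* Fix $\eta\in\mathbb R$. The roots $\kappa_\pm$ of $\kappa^2+\eta\kappa=\varsigma\lambda$ satisfy $|\kappa_\pm|\sim\lambda^{1/2}$ and $|\kappa_+-\kappa_-|\sim2\lambda^{1/2}$. Also
$$W(0,\kappa_\pm)=V'(0,\eta,\lambda)-\kappa_\mp V(0,\eta,\lambda).$$
By (7.2), both $V(0,\eta,\lambda)$ and $V'(0,\eta,\lambda)$ are $O(e^{-c\lambda/4})$ as $\lambda\to\infty$.

A continuous function on $[0,\varepsilon]$ whose Laplace transform has this decay vanishes on $[0,\min(c/4,\varepsilon)]$. This is a standard consequence of the Phragmén–Lindelöf principle. Since $c$ does not depend on $\eta$, it follows that $u=u_x=0$ on the plane $x=0$ near the origin.

This plane is noncharacteristic, so Holmgren's theorem gives $u=0$ near the origin. This contradicts $0\in\operatorname{supp}u$, and proves (1.1). ∎
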